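# $L^2$-Betti numbers of arbitrary hypersurface complements, and a logarithmic vanishing theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maxim proved that the $L^2$-Betti numbers of an affine hypersurface complement are concentrated in the middle degree, provided that the hypersurface is in general position at infinity and the covering is admissible. We remove the first hypothesis and obtain a sharp vanishing range for every hypersurface. We then prove a vanishing theorem for coverings of smooth quasi-projective varieties that assumes neither hypothesis. The method also proves Eyssidieux's conjecture on the $L^2$ intersection cohomology of subvarieties of Kähler hyperbolic manifolds.

## 1. Introduction

Let $U$ be a smooth connected complex variety of dimension $n$, and let $\alpha:\pi_1(U)\to\Gamma$ be a homomorphism to a countable group. Another homomorphism *factors through* $\alpha$ if it is trivial on $\ker\alpha$. We call $(U,\alpha)$ *concentrated* if
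$$b_k^{(2)}(U,\alpha)=0\ \ (k\ne n),\qquad b_n^{(2)}(U,\alpha)=(-1)^n\chi(U).$$
For affine $U$ this is equivalent to vanishing for $k<n$.

For a nonconstant polynomial $f$ on $\mathbb C^n$, put $X=f^{-1}(0)$ and $M=\mathbb C^n\setminus X$. Call $\alpha$ *admissible* if $f_*:\pi_1(M)\to\mathbb Z$ factors through it. Let $H_\infty\subset\mathbb P^n$ be the hyperplane at infinity.

### Previous results

Concentration was known in the following cases.

* Universal covers of complements of essential hyperplane arrangements (Davis–Januszkiewicz–Leary [DJL]).
* $\bar X$ transversal to $H_\infty$ and $\alpha$ admissible (Maxim [Ma], after [FLM] for $n=2$). The Novikov homology version in [FM] also assumes transversality.
* Smooth closed subvarieties of tori, when a generic character factors through $\alpha$ (Liu–Maxim–Wang [LMW]).
* Stein complements of normal crossing divisors, when every local fundamental group at the boundary injects into $\Gamma$ (Dingoyan–Schumacher [DS]).

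For compact Kähler manifolds, concentration holds when the lifted Kähler form has a bounded primitive (Gromov [G]) or one of linear growth (Jost–Zuo [JZ], Cao–Xavier [CX]). Eyssidieux [E1] extended Gromov's method to variations of Hodge structure on compact manifolds.

For constant coefficients, vanishing ranges for fibres of polynomials in terms of singularities at infinity are due to Siersma–Tibăr, Brélivet and others; see Maxim–Messina [MM]. They are the model for Theorem 1.

### New results

Let $K(f)\subset\mathbb P^n$ be the set of limits of sequences $z_m\in\mathbb C^n$ such that
$$f(z_m)\to c\in\mathbb C^*,\qquad (1+|z_m|)\,|df(z_m)|\to0. \tag{1}$$
This is a projective algebraic set (§2). Put $\delta(f)=\max(0,\dim K(f))$, with $\dim\emptyset=-1$.

Fix a Whitney stratification of $\bar X$. Let $T\subset\bar X\cap H_\infty$ be the set where $H_\infty$ is not transversal to the strata.

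**Theorem 1.** *Let $f$ be any nonconstant polynomial, let $\delta=\delta(f)$, and let $\alpha$ be admissible.*

*(a) $b_k^{(2)}(M,\alpha)=0$ for $k<n-\delta$. In the same range, the $L^2$-Betti numbers of the infinite cyclic cover are finite. If $\delta=0$, then $(M,\alpha)$ is concentrated.*

*(b) $\delta\le\dim T+1$, and $\delta\le\max\{0,\ \dim T,\ \dim\operatorname{Crit}(f|_M)\}$.*

*(c) The vanishing range is sharp for every $n$ and every $0\le\delta<n$.*

*(d) For every polynomial $f_0$ and a general linear form $\ell$, one has $\delta(f_0+\ell)=0$.*

The two main theorems of [Ma] are the case $T=\emptyset$. By (b), finitely many tangencies of any type are harmless if $f|_M$ has isolated critical points. By (d), concentration occurs for every leading form.

Now let $U=Y\setminus D$, where $Y$ is smooth projective and $D=\sum D_i$ has simple normal crossings. Let $\alpha$ be arbitrary. Call $D_i$ *cuspidal* if its meridian has infinite order in $\Gamma$. "VHS" means polarized integral variation of Hodge structure.

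Let $P(\alpha)\subset H^2(Y;\mathbb R)$ be the span of the following classes.

1. The classes of the cuspidal components.
2. The classes $h^*[\beta]$. Here $h:Y\to B$ is a smooth map to a closed Riemannian manifold such that $\pi_1(U)\to\pi_1(B)$ factors through $\alpha$, and $\beta$ is a closed 2-form whose lift to the universal cover of $B$ has a primitive of at most linear growth.
3. The Griffiths classes $\lambda(\mathbb V)=\sum_p c_1(\bar F^p)$. Here $\mathbb V$ is a VHS on $U$ with unipotent local monodromy whose monodromy factors through $\alpha$, and the $\bar F^p$ are the canonically extended Hodge bundles.

**Theorem 2.** *If $P(\alpha)$ contains a class $[\omega]+\sum a_i[D_i]$ with $\omega$ Kähler and all $a_i\ge0$, then $b_k^{(2)}(U,\alpha)=0$ for $k<n$.*

Meridians of finite order are allowed, and $\Gamma$ need not be residually finite. For $D=\emptyset$ one recovers the vanishing of $L^2$-Betti numbers in [G, JZ, CX] for projective manifolds.

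**Corollary 3.** *(a) Let $X$ be any hypersurface. Let $\pi:Y\to\mathbb P^n$ be a log resolution of $\bar X\cup H_\infty$ by smooth blow-ups away from $M$. Suppose that, for one irreducible component $C$ of $\bar X\cup H_\infty$, all components of $\pi^{-1}(C)$ are cuspidal. Then $(M,\alpha)$ is concentrated.*

*(b) Let $U$ be smooth and affine, for example any hypersurface complement. Let $a:U\to G$ be a morphism to a semi-abelian variety, and let $\mathbb V$ be a VHS on $U$. Suppose that $a$ and the period map are not both constant on any nonconstant holomorphic disc. If $a_*$ and the monodromy of $\mathbb V$ factor through $\alpha$, then $(U,\alpha)$ is concentrated.*

Part (b) has no properness or transversality hypothesis. With $\mathbb V=0$ it contains the result of [DJL]. By Torelli's theorem it applies to the universal cover of the discriminant complement of any polynomial family of plane curves of degree at least 3 in which each smooth curve occurs finitely often up to isomorphism.

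Our last result was conjectured by Eyssidieux [E2, §1]. A compact Kähler manifold is *Kähler hyperbolic* if some Kähler form has a bounded primitive on the universal cover. We normalize $IC_Z$ to be $\mathbb C$ on the smooth locus.

**Theorem 4.** *Let $Z$ be a connected closed analytic subset, of pure dimension $d$, of a compact Kähler hyperbolic manifold. Let $\Gamma=\pi_1(Z)$. Then the unreduced cohomology $H^k(Z;IC_Z\otimes\ell^2\Gamma)$ vanishes for $k\ne d$.*

## 2. Proof of Theorem 1

The set $S$ of values $c$ occurring in (1) is finite, and $f$ is a locally trivial fibration over $\mathbb C^*\setminus S$. This is the theorem on generalized critical values; see [KOS].

Take the closure in $\mathbb P^n\times\mathbb C^*\times\mathbb C^{n+n^2}$ of the image of $M$ under
$$z\mapsto(z,f,(\partial_jf),(z_i\partial_jf)).$$
Its fibre over $0\in\mathbb C^{n+n^2}$ is Zariski closed, lies in $\mathbb P^n\times S$, and projects onto $K=K(f)$. So $K$ is algebraic.

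**(a)** Choose $0<r<R$ with $S\subset\{r<|t|<R\}$. Put
$$A=\{r\le|f|\le R\},\qquad A_0=\{|f|=r\},\qquad\nu=\log|f|.$$
The inclusion $A\subset M$ is a homotopy equivalence. We show that $(A,A_0)$ is $(n-\delta-1)$-connected, by a Levi form argument in the style of Andreotti–Frankel. Give $\mathbb C^n$ the metric $|dz|^2/(1+|z|^2)$.

Choose linear forms $\ell_0,\dots,\ell_\delta$ on $\mathbb C^{n+1}$ with no common zero on $K$. Choose an open neighbourhood $\Omega$ of $K$ and $b\in C^\infty(\mathbb P^n)$ such that, near $\bar\Omega$,
$$b([\zeta])=\log\Big(\sum|\ell_i(\zeta)|^2/|\zeta|^2\Big).$$
Put $\psi=\log(1+|z|^2)+2b$. This function is proper and bounded below on $\mathbb C^n$, and $|d\psi|$ is bounded. Near $\bar\Omega$,
$$\psi=2\log\sum|\ell_i(1,z)|^2-\log(1+|z|^2).$$
The Levi form of the first term has rank at most $\delta$. Hence the Levi form of $\psi$ is negative definite there on a complex subspace of dimension $n-\delta$.

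By the definitions of $K$ and $S$, there is $\kappa>0$ with $|d\nu|\ge\kappa$ on $(A\setminus\Omega)\cup\partial A$. Take $\varepsilon>0$ small, and let $h$ be a Morse function close to $\nu+\varepsilon\psi$ in the strong $C^2$ topology. Since $\nu$ is pluriharmonic, we can arrange that:

* $h|_A$ is proper and bounded below;
* $|d(h-\nu)|<\kappa/2$;
* on $A\cap\Omega$, the Levi form of $h$ is negative definite on some $(n-\delta)$-dimensional complex subspace $W$ of each tangent space.

All critical points of $h$ in $A$ are then interior and lie in $\Omega$. At such a point, a real subspace $Q\subset W$ on which the Hessian is nonnegative satisfies $Q\cap iQ=0$. So the index is at least $n-\delta$.

The field $-\nabla h$ points out of $A$ along $A_0$, and into $A$ along the rest of the boundary. By properness, every trajectory either reaches $A_0$ or converges to a critical point. Trajectories of the second kind fill countably many stable manifolds, each of codimension at least $n-\delta$. A map $(D^k,\partial D^k)\to(A,A_0)$ with $k<n-\delta$ can be perturbed to miss them, and the flow then pushes it into $A_0$. This proves the connectivity claim.

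Each component of $A_0$ is a mapping torus with connected fibre of finite homotopy type. Its natural homomorphism to $\mathbb Z$ factors through $\alpha$. By Lück's theorem [Lü, Thm. 1.39], all its $L^2$-Betti numbers vanish. For $k<n-\delta$, the map $H_k(A_0)\to H_k(M)$ is onto for all local coefficients. Thus $b_k^{(2)}(M,\alpha)=0$.

The same connectivity holds in the infinite cyclic cover, where the preimage of $A_0$ has finite homotopy type. This gives the finiteness assertion.

**(b)** Clearly $K\cap\mathbb C^n=\operatorname{Crit}(f|_M)$. Both inequalities therefore follow from $K\cap H_\infty\subset T$, which we now prove.

Let $z_m\to x\in H_\infty$ satisfy (1). After renumbering, $u=1/z_n$ and $w_j=z_j/z_n$ are coordinates near $x$. Write $f=u^{-e}F(u,w)$ with $e=\deg f$. Then $F(x)=0$.

The vector fields $u\partial_u=-\sum z_j\partial_j$ and $\partial_{w_j}=z_n\partial_j$ have Euclidean length at most $|z|$. So (1) gives
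$$uF_u/F\to e,\qquad F_{w_j}/F\to0.$$
Hence $\ker dF(z_m)\to T_xH_\infty$.

Every Whitney stratification of $\{F=0\}$ satisfies Thom's condition $a_F$ [BMM]: such a limit contains the tangent space of the stratum through $x$. Therefore $x\in T$.

**(c)** Take $f=z_1^2+\dots+z_m^2-1$ with $1\le m\le n$. Then $K$ is the closure of $\{z_1=\dots=z_m=0\}$, so $\delta=n-m$. We have $M=M'\times\mathbb C^{n-m}$, with $\chi(M')=1-\chi(S^{m-1})=(-1)^m$. Part (a), applied to $M'$, gives $b^{(2)}_{n-\delta}(M,\alpha)=1$.

**(d)** The map $df_0:\mathbb C^n\to\mathbb C^n$ is proper over a dense Zariski open subset of the target. If $-d\ell$ lies in that subset, then $|d(f_0+\ell)|$ is bounded away from zero outside a compact set. So $K$ misses $H_\infty$ and is finite. ∎

## 3. Four lemmas on harmonic forms

Let $(Z,\omega)$ be a complete Kähler manifold. Forms take values in a flat Hilbert bundle $E$, the complexification of an orthogonal representation. Let $\mathcal H(Z)$ be the space of $L^2$ harmonic forms, and let $\Pi$ be the orthogonal projection onto it.

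We use the following standard facts (see [G]). The space $\mathcal H(Z)$ is the reduced $L^2$-cohomology. The projection $\Pi$ commutes with $*$, $L$, $\Lambda$ and the type decomposition. The pairing $\int u\wedge v$ descends to a perfect pairing on reduced cohomology.

Call a bounded closed 2-form $\beta$ *null* if it acts as zero on reduced cohomology. Equivalently, $\int\beta\wedge u\wedge v=0$ for all closed $L^2$ forms $u,v$.

**Lemma 5** ([G, JZ, CX]). *If $Z$ is connected and $\beta=d\eta$ is bounded, with $|\eta|$ of at most linear growth, then $\beta$ is null.*

*Proof.* Choose cutoffs $\chi_R$ equal to 1 on the ball of radius $R$, supported in the ball of radius $2R$, with $|d\chi_R|\le2/R$. Then
$$\int\chi_R\,\beta\wedge u\wedge v=-\int d\chi_R\wedge\eta\wedge u\wedge v.$$
The right side is at most a constant times the integral of $|u||v|$ outside the ball of radius $R$. This tends to zero. ∎

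**Lemma 6.** *Let $\beta,\beta'$ be bounded closed $(1,1)$-forms with $0\le\beta'\le C\beta$. If $\beta$ is null, so is $\beta'$.*

*Proof.* For $t\ge0$, the Kähler metric $\omega_t=\omega+t\beta$ is quasi-isometric to $\omega$. So the reduced cohomology and its pairing do not depend on $t$. Neither does the $(p,q)$-part, which consists of the classes with a closed $L^2$ representative of type $(p,q)$. Since $\beta$ is null, the Lefschetz operator on reduced cohomology does not depend on $t$ either.

By the Lefschetz decomposition and the Hodge–Riemann formula, these data determine the norm of the harmonic representative of a class. So the Hilbert norm on reduced cohomology is independent of $t$.

The pointwise norm of $\beta'$ with respect to $\omega_t$ is $O(1/t)$. Hence the operator induced by $\beta'$ has norm $O(1/t)$, and so it is zero. ∎

For a VHS with Higgs field $\theta$, the *Griffiths form* is $\sum_p c_1(F^p)$, computed with the Hodge metric. As a Hermitian form it is a positive constant times $\xi\mapsto|\theta(\xi)|^2$.

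**Lemma 7.** *Suppose that $Z$ is connected and carries a VHS with trivial monodromy and bounded $\theta$. Then its Griffiths form is null.*

*Proof.* As in [E1], the aim is a plurisubharmonic function with bounded gradient. The flat connection is $\nabla^h+\theta+\theta^*$, where $\nabla^h$ is unitary and $\theta$ is holomorphic. Put $\Theta=\theta(\xi)$ for a coordinate vector field $\xi$. A flat section $v$ satisfies
$$\partial_\xi|v|^2=-2\langle\Theta v,v\rangle,\qquad\partial_{\bar\xi}\partial_\xi|v|^2=2|\Theta v|^2+2|\Theta^*v|^2.$$
Writing $\perp$ for the component orthogonal to $v$, we get
$$\partial_{\bar\xi}\partial_\xi\log|v|^2=2\,\frac{|(\Theta v)^\perp|^2+|(\Theta^*v)^\perp|^2}{|v|^2}.$$

Take a flat basis $v_1,\dots,v_N$ and set $\varphi=\sum_k\log|v_1\wedge\dots\wedge v_k|^2$. Apply the formulas to the exterior powers. They give $|\partial_\xi\varphi|\le C|\Theta|$ and, in the orthonormal basis obtained by Gram–Schmidt,
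$$\partial_{\bar\xi}\partial_\xi\varphi=2\sum_{i,j}|i-j|\,|\Theta_{ij}|^2.$$

The matrix $\Theta$ is nilpotent, and a nonzero nilpotent matrix is not diagonal. The nilpotent matrices of norm 1 form a compact set. So the last expression lies between $c|\Theta|^2$ and $C|\Theta|^2$, with $c>0$.

Thus $i\partial\bar\partial\varphi$ is bounded and has a bounded primitive, and a multiple of it dominates the Griffiths form. Apply Lemmas 5 and 6. ∎

Next let $Z'\subset Z$ be a closed smooth divisor, and suppose that restriction $\mathcal H(Z)\to L^2(Z')$ is bounded. Define bounded operators $r:\mathcal H^k(Z)\to\mathcal H^k(Z')$ and $g:\mathcal H^k(Z')\to\mathcal H^{k+2}(Z)$ by
$$rx=\Pi(x|_{Z'}),\qquad\int_Z gy\wedge x=\int_{Z'}y\wedge rx.$$

**Lemma 8.** *One has $g^*=[r,\Lambda]$ and $r^*=[\Lambda,g]$.*

*Proof.* At a point of $Z'$, let $\sigma$ be the unit area form of the normal line. Write $x=x_0+x_1+x_2\wedge\sigma$, where $x_0,x_2$ are tangential and $x_1$ has exactly one normal factor. Then
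$$(*x)|_{Z'}=*x_2,\qquad(\Lambda x)|_{Z'}-\Lambda(x|_{Z'})=x_2.$$
Applying $\Pi$ gives $r(*x)=*[r,\Lambda]x$ for harmonic $x$. Therefore
$$\langle gy,x\rangle=\int_{Z'}y\wedge r(*\bar x)=\langle y,[r,\Lambda]x\rangle,$$
which is the first identity.

Its adjoint is $g=[L,r^*]$. Since $[r,L]=0$, we have $[\Lambda,r^*]=0$. On $k$-forms, $[L,\Lambda]$ is $k$ minus the dimension, and $r^*$ lowers this number by one. Hence $[\Lambda,g]=[[\Lambda,L],r^*]=r^*$. ∎

## 4. Comparison with topology

Let $Z$ be a smooth variety with a complete Kähler metric. Write $H^k(Z)$ and $H^k_c(Z)$ for cohomology with coefficients in $E$. Let $\bar H^k(Z)$ be the quotient of $H^k(Z)$ by the classes that pair to zero with $H_c^*(Z)$. By Poincaré duality, this is the reduced cohomology of a finite simplicial model. For $E=\ell^2\Gamma$ its dimension is $b^{(2)}_k$.

A closed $L^2$ form $u$ has the same class in $\bar H(Z)$ as $\Pi u$. Let $\iota:\mathcal H(Z)\to\bar H(Z)$ be the natural map. For compact $Z$ it is bijective, by the Hodge–de Rham theorem.

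In the setting of Lemma 8, $\iota$ takes $r$ to the topological restriction. If $\iota$ is injective for $Z'$, it also takes $g$ to the Gysin map. Indeed, for a closed compactly supported form $u$ we then have $r\Pi u=\Pi(u|_{Z'})$, and so $\int_Z gy\wedge u=\int_{Z'}y\wedge u$.

For the rest of this section and in §5, take $E=\ell^2\Gamma$. Let $\mathcal N$ be the von Neumann algebra of operators on $\ell^2\Gamma$ that commute with $\Gamma$.

An element of an $\mathcal N$-module is *negligible* if it is killed by projections of trace arbitrarily close to 1. A module is negligible if all its elements are. These are exactly the modules of dimension zero [Sa, Thm. 2.4]. They are therefore closed under submodules, quotients and extensions.

A Hilbert module has no nonzero negligible elements. For a complex of Hilbert modules of finite $\mathcal N$-dimension, the map from cohomology to reduced cohomology has negligible kernel. Working modulo such modules in Hodge theory is an idea of Dingoyan [Di].

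Let $Z=\bar Z\setminus\Delta$, where $\bar Z$ is smooth projective and $\Delta$ is a simple normal crossing divisor. We use a metric of Poincaré type,
$$\omega_P=\omega-\varepsilon\sum_j i\partial\bar\partial\log(-\log|s_j|^2),$$
where the $s_j$ define the components of $\Delta$. It is complete and cohomologous to $\omega$ on $Z$. Locally it is quasi-isometric to a product of hyperbolic cusps and Euclidean discs. Its lifts to the universal covers of these charts have bounded geometry (see [DS, §2]).

**Proposition 9.** *If every component of $\Delta$ is cuspidal, then $\iota$ is injective. Moreover, $\iota$ and $H_c^*(Z)\to\bar H^*(Z)$ are isomorphisms modulo negligible modules.*

*Proof.* **Step 1: one cusp.** We use Hardy's inequality, as Zucker did [Zu]. Consider the cusp $x\in\mathbb R/\mathbb Z$, $y>1$, with metric $(dx^2+dy^2)/y^2$. Take the $L^2$ de Rham complex, with maximal domain, for a unitary flat line bundle with monodromy $\tau\ne1$.

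This complex is acyclic. Indeed, integrating contraction with $\partial_x$ over one full turn gives a bounded null-homotopy of $\tau-1$.

An $L^2$ form $k\,dy\wedge dx$ has the primitive $-(\int_y^\infty k)\,dx$. By Hardy's inequality, the primitive has at most twice the norm of the form.

For sections $u$, Hardy's inequality gives
$$\int_1^\infty|u|^2y^{-2}\,dy\le C\Big(\int_1^\infty|u_y|^2\,dy+\int_1^2|u|^2\,dy\Big).$$
Combine this with the Poincaré inequality on the square $(0,1)\times(1,2)$. We get $\|u\|\le C\|du\|$ whenever $u$ has mean zero on that square.

These two estimates are uniform in $\tau$. So there is $c>0$, independent of $\tau$, such that the spectral projection $P_\tau$ of the Laplacian for $[0,c)$ has rank at most 1 in degree 0, and rank 0 in degree 2. By acyclicity, its total rank is at most 2. The operator $K_\tau=d^*(dd^*+d^*d)^{-1}(1-P_\tau)$ satisfies
$$dK_\tau+K_\tau d=1-P_\tau,\qquad\|K_\tau\|\le c^{-1/2}.$$
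On a Euclidean disc there is an analogous bounded homotopy, with $P$ the projection onto constants.

**Step 2: a chart.** Let $W$ be a product of $a$ cusps and some discs. The monodromies $T_1,\dots,T_a$ are commuting unitary operators. None has a nonzero fixed vector, because the meridians have infinite order.

Decompose $\ell^2\Gamma$ over their joint spectrum, and apply Step 1 in the $j$th variable. This gives bounded $\mathcal N$-linear operators $P_j,K_j$, taken with the usual signs, such that
$$dK_j+K_jd=1-P_j.$$
The identity holds on the maximal domain of $d$. To check it, pair with a test form in the other variables; the result lies in the one-variable maximal domain.

Thus the $L^2$ complex of $W$ is homotopy equivalent to the range of $P=\prod_jP_j$, on which $d$ is bounded. For $a=0$ this is the Poincaré lemma.

In general, $P$ is a measurable field of projections of rank at most $2^a$ over the joint spectrum. Its range therefore embeds in $(\ell^2\Gamma)^{2^a}$ and has finite $\mathcal N$-dimension.

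Suppose $a\ge1$. Then $T_1-1$ is null-homotopic, so $T_1$ fixes every harmonic element of this range. Hence there are no nonzero harmonic elements, and the $L^2$-cohomology of $W$ is negligible. The same argument, applied to the Koszul complex of the $T_j-1$, shows that $H^*(W)$ is negligible.

**Step 3: globalization.** Let $j:Z\to\bar Z$ be the inclusion. Let $\mathcal L$ be the complex of sheaves of forms $u$ such that $u$ and $du$ are $L^2$ locally on $\bar Z$. These sheaves are fine, since smooth functions on $\bar Z$ have bounded differential. So $\mathcal L$ computes the unreduced $L^2$-cohomology $H_{(2)}(Z)$.

There are natural maps $j_!E\to\mathcal L\to Rj_*E$. Let $\mathcal F$ be a cohomology sheaf of the cone of $j_!E\to\mathcal L$, or of the cone of $j_!E\to Rj_*E$. By Step 2, every germ of $\mathcal F$ is represented by a negligible section.

Every section of $\mathcal F$ is therefore negligible on any relatively compact open subset of its domain: use a finite cover and intersect the projections. So every Čech cochain on the compact space $\bar Z$ becomes negligible after passing to a finite cover and shrinking it. Hence $H^*(\bar Z;\mathcal F)$ is negligible. It follows that the maps
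$$H_c(Z)\to H_{(2)}(Z)\to H(Z)\to\bar H(Z)$$
are isomorphisms modulo negligible modules.

The map $H_{(2)}(Z)\to\bar H(Z)$ is the surjection $\Pi$ followed by $\iota$. So $\iota$ has negligible kernel and cokernel. The kernel lies in a Hilbert module and is therefore zero. ∎

## 5. Proof of Theorem 2

**Reductions.** Kawamata's covering lemma ([Ka]; [La, Prop. 4.1.12]) gives a finite cover $\pi:Y'\to Y$ with $Y'$ smooth and $\pi^*D_i=m_iD_i'$. Here the $m_i$ are prescribed and $\sum D_i'$ has simple normal crossings. Take $m_i$ to be the order of the meridian when that order is finite, and 1 otherwise.

The hypothesis pulls back, since a finite pullback of a Kähler class is Kähler. The map $\pi^*$ is injective on $\bar H(U)$, because it multiplies the pairing with $H_c(U)$ by $\deg\pi$. So we may assume that every noncuspidal meridian lies in $\ker\alpha$.

The Kähler cone is open, so we may also assume that all $a_i>0$.

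Let $V$ be the complement in $Y$ of the cuspidal components. Then $\alpha$ is defined on $\pi_1(V)$. From now on $i$ indexes only noncuspidal components. Put
$$V_I=V\cap\bigcap_{i\in I}D_i,\qquad V_\emptyset=V.$$
Give $V$ a Poincaré type metric in the class $[\omega]$, and restrict it to each $V_I$. Proposition 9 applies to every $V_I$.

Restriction $\mathcal H(V_I)\to L^2(V_{I\cup i})$ is bounded. To see this, lift a harmonic form $x$ to the universal cover of a chart. Bounded geometry and the interior elliptic estimate bound $|x|^2$ at a point by a constant times its integral over a polydisc of fixed radius. Since $|x|^2$ is periodic, integrating over a fundamental domain in the divisor gives the bound. Finitely many charts suffice.

We thus have operators $r_i,g_i$ as in Lemma 8. They correspond to the topological restriction and Gysin maps.

**Classes in $P(\alpha)$ act as zero on $\mathcal H(V_I)\subset\bar H(V_I)$.** Classes of type 1 vanish on $V$. For the other two types, view $\ell^2\Gamma$-valued forms as scalar forms on the $\Gamma$-cover of $V_I$, and work on each component of that cover.

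For type 2, $h$ lifts to a Lipschitz map to the universal cover of $B$. Lemma 5 applies.

For type 3, the VHS has trivial monodromy around the noncuspidal components, so it extends to $V$. Its Higgs field is bounded in the Poincaré metric by the Schwarz lemma. For both facts see [Sc, §§3–4]. Its Griffiths form represents $\lambda(\mathbb V)|_V$, and Lemma 7 applies.

**A Nakano identity.** The following computation imitates the proof of the Akizuki–Nakano theorem. Let the $e_i$ generate an exterior algebra, and let $e_i^\vee$ denote contraction. Put
$$\mathcal C^{p,k}=\bigoplus_{|I|=p}\mathcal H^k(V_I)\otimes e_I,\qquad\|x\otimes e_I\|^2=\Big(\prod_{i\in I}a_i\Big)\|x\|^2,$$
$$\rho=\sum_ir_i\otimes(e_i\wedge\cdot),\qquad\gamma=\sum_ia_i\,g_i\otimes e_i^\vee.$$
With these weights, Lemma 8 gives
$$\rho^*=[\Lambda,\gamma],\qquad\gamma^*=[\rho,\Lambda]. \tag{2}$$

Both $g_ir_i$ and $r_ig_i$ are cup product with $[D_i]$. For $i\ne j$, transversality gives $r_jg_i=g_ir_j$. These topological identities hold on harmonic forms because $\iota$ is injective.

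The mixed terms of $\rho\gamma+\gamma\rho$ therefore cancel, leaving cup product with $\sum a_i[D_i]$. Since $[\omega]+\sum a_i[D_i]$ acts as zero,
$$\rho\gamma+\gamma\rho=-L.$$
Take the commutator with $\Lambda$ and use (2). Since $\dim V_I=n-p$, we obtain on $\mathcal C^{p,k}$
$$\rho\rho^*+\rho^*\rho=\gamma\gamma^*+\gamma^*\gamma+(p+k-n). \tag{3}$$
For $p+k>n$ the left side is thus invertible. So $(\mathcal C,\rho)$ is exact in those bidegrees.

**Conclusion.** The extension by zero of $E|_U$ to $V$ is resolved by
$$E_V\to\bigoplus_{|I|=1}E_{V_I}\to\bigoplus_{|I|=2}E_{V_I}\to\cdots.$$
This gives a spectral sequence
$$E_1^{p,k}=\bigoplus_{|I|=p}H_c^k(V_I)\ \Longrightarrow\ H_c^{p+k}(U).$$
By Proposition 9, $(E_1,d_1)$ is isomorphic to $(\mathcal C,\rho)$ modulo negligible modules. Hence $H_c^m(U)$ is negligible for $m>n$. Poincaré duality gives $b_k^{(2)}(U,\alpha)=0$ for $k<n$. ∎

## 6. Proof of Corollary 3

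We use the following standard fact. If $\pi$ is a composite of smooth blow-ups and $A$ is ample, then $\pi^*A$ is the sum of an ample $\mathbb Q$-divisor and an effective exceptional $\mathbb Q$-divisor.

**(a)** The class $\pi^*[C]$ lies in $P(\alpha)$. By the fact just stated, it has the form required in Theorem 2.

**(b)** The group $G$ is a $(\mathbb C^*)^s$-bundle over an abelian variety. Let $\bar G$ be the associated $(\mathbb P^1)^s$-bundle. It has an ample divisor $A_G$ that is the sum of the boundary and a divisor pulled back from the abelian variety.

Choose $Y$ so that $a$ extends to $\bar a:Y\to\bar G$. The local monodromies of $\mathbb V$ are quasi-unipotent [Sc, §4]. After a Kawamata cover, as in §5, we may assume that they are unipotent.

Suppose $\bar a$ maps $D_i$ into the boundary of $\bar G$. Then some local torus coordinate has a zero or a pole along $D_i$. So the meridian has nonzero image in $\mathbb Z^s\subset\pi_1(G)$, and $D_i$ is cuspidal. Classes from the abelian variety are of type 2, since constant 2-forms on a vector space have linear primitives. Therefore
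$$N=\bar a^*A_G+\lambda(\mathbb V)\in P(\alpha).$$

We need two facts about the Griffiths class. It is nef, by the semipositivity theorem [Ka] applied to $\bigotimes_p\bigwedge^{\operatorname{rk}F^p}\mathbb V$. Also, the powers of the Griffiths form $\beta$ represent the powers of $\lambda(\mathbb V)$ as currents ([CKS, §5], [Ko, §5]).

So $N$ is nef. Let $Z\subset Y$ be irreducible of dimension $e>0$ and not contained in $D$. Applying the second fact on a resolution of $Z$ gives
$$N^e\cdot Z=\int_{Z\cap U}(a^*\omega_G+\beta)^e,$$
where $\omega_G$ is a Kähler form in the class of $A_G$. By hypothesis, $a$ and the period map together form an immersion at a general point of $Z$. Hence the integral is positive. In particular, $N$ is big.

Nakamaye's theorem [La, Thm. 10.3.5] says that, for $A$ ample and $\varepsilon>0$ small and rational, the stable base locus of $N-\varepsilon A$ is the union of the positive-dimensional subvarieties $Z$ with $N^{\dim Z}\cdot Z=0$. So some linear system $|m(N-\varepsilon A)|$ has its base locus in $D$.

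Resolve it by a composite $\pi$ of smooth blow-ups over $D$, keeping normal crossings. Then $\pi^*(m(N-\varepsilon A))$ is a free divisor plus an effective boundary divisor. Also $\pi^*A$ is ample plus an effective boundary $\mathbb Q$-divisor.

Hence $\pi^*N$ is ample plus an effective boundary $\mathbb Q$-divisor. It lies in $P(\alpha)$ for the new compactification, and Theorem 2 applies. ∎

## 7. Proof of Theorem 4

We may assume $d\ge1$. The ambient Kähler hyperbolic manifold $(B,\omega_B)$ is projective [G]; fix a projective embedding.

Let $\mu:W\to Z$ be a projective resolution. For a general hyperplane $H$, the divisor $W'=\mu^{-1}(Z\cap H)$ is smooth. Give $W$ a Kähler metric.

To control unreduced cohomology, we take $E$ to be the Hilbert ultrapower of $\ell^2\Gamma$ along a nonprincipal ultrafilter on $\mathbb N$. It defines flat Hilbert bundles on $Z$, $W$ and $W'$.

**Step 1: $\mu^*\omega_B$ is null on $W$ and on $W'$.** Triangulate $W$, and let $w$ be the Whitney map from cochains to forms. Every class with coefficients in $E$ is represented by $w(x)$ for a cocycle $x$. Such an $x$ is given by a bounded sequence of $\ell^2\Gamma$-valued cochains $x_m$, with $\|dx_m\|\to0$ along the ultrafilter.

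For two such cocycles $x,y$, the integral $\int\mu^*\omega_B\wedge w(x)\wedge w(y)$ is the ultralimit of the corresponding integrals for $x_m,y_m$. The latter are integrals over the $\Gamma$-cover of $W$, where $\mu^*\omega_B$ has a bounded primitive. By Stokes' theorem they are bounded by
$$C(\|dx_m\|\,\|y_m\|+\|x_m\|\,\|dy_m\|),$$
which tends to zero. The same argument applies to $W'$.

**Step 2: the Gysin map vanishes on reduced cohomology.** The class $[W']$ is represented by the pullback of the Fubini–Study form, which is at most $C\mu^*\omega_B$. By Lemma 6, this form is null on $W$ and on $W'$. Thus $gr=0$ and $rg=0$.

Lemma 8 now gives
$$rr^*r=r\Lambda gr-rg\Lambda r=0.$$
So $(r^*r)^2=0$, and hence $r=0$. Therefore $g=0$.

**Step 3: conclusion.** An adapted triangulation assigns to a constructible complex $\mathcal P$ on $Z$ a finite complex of finitely generated free $\mathbb C\Gamma$-modules. Tensoring it with $E$ computes $H^*(Z;\mathcal P\otimes E)$. The construction is functorial up to chain homotopy and compatible with Verdier duality; see [E2]. In particular, reduced cohomology is defined and functorial.

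By the decomposition theorem [BBD], $IC_Z$ is a direct summand of $R\mu_*\mathbb C_W$. So $H^k(Z;IC_Z\otimes E)$ is a direct summand of $H^k(W;E)$. This splitting is compatible with reduction and with restriction to open subsets of $Z$.

Let $k>d$. Since $Z\setminus H$ is affine, Artin vanishing gives $H^k(Z\setminus H;IC_Z\otimes E)=0$. This holds for weakly constructible complexes, and hence for local systems of infinite rank [KS, Thm. 10.3.8].

Every class in our summand therefore restricts to zero on $W\setminus W'$, and so lies in the image of the Gysin map. By Step 2 it is zero in reduced cohomology. By self-duality of $IC_Z$, the reduced cohomology of $IC_Z\otimes E$ also vanishes for $k<d$.

Finally, let $\Delta_k$ be the Laplacian of the finite complex computing $H^*(Z;IC_Z\otimes\ell^2\Gamma)$, with $k\ne d$. If $0$ were in its spectrum, there would be unit vectors $x_m$ with $\Delta_kx_m\to0$. They would define a nonzero harmonic cochain with coefficients in $E$, which we have excluded. So $\Delta_k$ is invertible, and $H^k(Z;IC_Z\otimes\ell^2\Gamma)=0$. ∎
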